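\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.05in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prob}{Problem}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\IR}{{\mathbb R}}
\newcommand{\ID}{{\mathbb D}}
\newcommand{\dint}{\operatorname{diam}_{\rm int}}
\newcommand{\dext}{\operatorname{diam}_{\rm ext}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[The Riesz--Fej\'er inequality on Riemann surfaces]
{The Riesz--Fej\'er inequality on Riemann surfaces and the intrinsic diameter of minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Riesz--Fej\'er inequality, with its constant $1/2$, from the disk to compact Riemann surfaces of any topological type, and from harmonic functions to maps into Cartan--Hadamard manifolds. It follows that any two points of a compact connected minimal surface in such a manifold can be joined, within the surface, by a curve shorter than half the boundary length. In Euclidean space we obtain the sharp intrinsic bound also for singular surfaces: the geodesic diameter of an indecomposable two-dimensional varifold of density at least one is at most half its total first variation. Finally, we show that the sharp extrinsic bound of Topping and Miura for closed surfaces is false for the intrinsic diameter.
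\end{abstract}

\maketitle

\section{Introduction and Main Results}\label{sec1}

Write $\ID$ for the open unit disk and $H^p$, $0<p<\infty$, for the Hardy spaces of analytic functions on $\ID$. Our starting point is the following theorem of Fej\'er and Riesz \cite{FR}.

\begin{Thm}[{\cite[Theorem 3.13]{Duren}}]\label{thmA}
Every $F\in H^p$ satisfies the sharp inequality
$$
\int_{-1}^1|F(x)|^p\,dx\le\frac12\int_0^{2\pi}|F(e^{i\theta})|^p\,d\theta .
$$
\end{Thm}

The general case reduces to $p=1$ by factorization, and for $p=1$ the theorem is a statement about lengths. If $F$ is the derivative of a conformal map, it shows that two points of the image can be joined, inside the image, by a curve no longer than half the perimeter. Riesz and Zygmund found that this persists for harmonic maps.

\begin{Thm}[{see \cite[Theorem 6.1.7]{Pav}}]\label{thmB}
If $f$ is a complex-valued harmonic function in a neighbourhood of $\overline{\ID}$, then
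$$
\int_{-1}^1\Big|\frac{\partial f}{\partial x}(x)\Big|\,dx\le\frac12\int_0^{2\pi}\Big|\frac{\partial}{\partial\theta}f(e^{i\theta})\Big|\,d\theta .
$$
\end{Thm}

On the disk the subject is by now well understood. Beckenbach \cite{Beck} replaced $|F|^p$ by a log-subharmonic function, which covers minimal surfaces of disk type. Kayumov, Ponnusamy and Sairam Kaliraj \cite{KPS} obtained the sharp form of Theorem \ref{thmA} for harmonic functions when $1<p\le2$, and Melentijevi\'c and Bo\v{z}in \cite{MB} did so for all $p>1$.

These results depend on simple connectivity. On the annulus $r<|z|<1$, the metric $|dz|/|z|$ has boundary length $4\pi$, while its diameter tends to infinity as $r\to0$. The harmonic function $\log|z|$ even has zero variation along the boundary. It is therefore not clear what the inequality should say on a general Riemann surface. Nor is it clear whether its geometric content holds for minimal surfaces with handles and several boundary curves.

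The second question has a literature of its own. For a compact connected immersed surface $M$, let $L$ be the total length of the boundary and $\mathbf H$ the trace of the second fundamental form. Let $\dint M$ be the diameter in the induced length metric, and $\dext M\le\dint M$ the diameter of the image in the ambient space. Topping \cite{Top08} proved that $\dint M\le C\int_M|\mathbf H|\,dA$ for closed surfaces in $\IR^n$. Versions with boundary or in curved spaces appear in \cite{CM,FS,Miura20,WZ}, and versions for varifolds in \cite{MS}. The constants in these works are not sharp. For the extrinsic diameter in $\IR^3$, sharp constants were conjectured in \cite{Top98,Miura20}. They have recently been established through estimates for the mean width, by Topping \cite{Top26} for closed embedded surfaces, with a variant for surfaces with boundary, and by Miura \cite{Miura26} for immersions.

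\begin{Thm}[\cite{Top26,Miura26}]\label{thmC}
Let $M$ be a compact connected surface immersed in $\IR^3$. If $M$ is closed, then $\dext M<\frac1{2\pi}\int_M|\mathbf H|\,dA$. If $M$ is minimal, then $\dext M\le L/2$.
\end{Thm}

The mean width depends only on the convex hull, so it gives no control of the curves lying on $M$, which are the subject of Theorems \ref{thmA} and \ref{thmB}. In this article we find a form of the Riesz--Fej\'er inequality that holds on every compact surface, and deduce the sharp intrinsic bound from it.

From now on, $M$ is a compact connected smooth Riemannian surface, not necessarily orientable. Its boundary $\partial M$ is smooth, possibly empty, and has outer unit conormal $\nu$. The target $N$ is a Cartan--Hadamard manifold, that is, a complete simply connected Riemannian manifold of nonpositive sectional curvature, of any dimension $n\ge1$. For a smooth map $f:M\to N$ put
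$$
\Lambda(f)=\int_{\partial M}|\partial_\nu f|\,ds+\int_M|\tau(f)|\,dA .
$$
Here $\tau(f)$ is the tension field. It equals $\Delta f$ when $N=\IR^n$, and it vanishes exactly when $f$ is harmonic.

Given distinct points $a,b\in M$, in the interior or on the boundary, let $u$ be the Green function with poles $a,b$ and Neumann boundary condition. Thus
\begin{equation}\label{green}
\int_M\langle\nabla u,\nabla\varphi\rangle\,dA=\varphi(b)-\varphi(a)\quad\mbox{for every Lipschitz function }\varphi .
\end{equation}
For a regular value $t$ of $u$, let $C_t=\{u=t\}$ and let
$$
\ell_f(t)=\int_{C_t}\Big|\frac{\partial f}{\partial s}\Big|\,ds
$$
be the length of its image. Both $\Lambda(f)$ and $\ell_f$ depend only on the conformal structure of $M$. Our main result is the following.

\begin{thm}\label{thm1}
For every smooth map $f:M\to N$ and all distinct $a,b\in M$,
\begin{equation}\label{main}
\int_{-\infty}^\infty\ell_f(t)\,dt\le\frac12\,\Lambda(f).
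\end{equation}
If $M$ is closed, then $1/2$ may be replaced by $1/4$. For every $M$ and $N$, the constant $1/2$ is sharp when $a\in\partial M$, and the constant $1/4$ is sharp when $M$ is closed.
\end{thm}

\begin{rem}
Theorem \ref{thm1} contains Theorem \ref{thmB}, and hence Theorem \ref{thmA}. Take $M=\overline{\ID}$, $a=-1$ and $b=1$. The coordinate $t+i\vartheta=\frac1\pi\log\frac{1+z}{1-z}$ maps $\ID$ onto the strip $|\vartheta|<1/2$, and $u=t$. Apply \eqref{main} to the harmonic conjugate of $f$. By the Cauchy--Riemann equations, the result is
$$
\int_{-1/2}^{1/2}\Big(\int_{-\infty}^\infty|f_t|\,dt\Big)d\vartheta\le\frac12\int_0^{2\pi}\Big|\frac{\partial}{\partial\theta}f(e^{i\theta})\Big|\,d\theta .
$$
The inner integral is convex in $\vartheta$, since $|f_t|$ is subharmonic and decays exponentially. Its value at $\vartheta=0$ is therefore at most its mean.
\end{rem}

The gradient lines of $u$ carry a unit flow from $a$ to $b$. When $f$ is conformal, the left side of \eqref{main} is the mean length of their images. This leads to the geometric form of the inequality.

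\begin{thm}\label{thm2}
Let $M$ be a compact connected surface immersed in a Cartan--Hadamard manifold $N$. Then
\begin{align}
\dint M&<\frac12\Big(L+\int_M|\mathbf H|\,dA\Big)&&\mbox{if }\partial M\ne\emptyset,\label{bdry}\\
\dint M&\le\frac14\int_M|\mathbf H|\,dA&&\mbox{if }\partial M=\emptyset.\label{closed}
\end{align}
In particular, a compact connected minimal surface in $N$, of any genus and with any number of boundary curves, satisfies
\begin{equation}\label{minimal}
\dint M<L/2 .
\end{equation}
The constant in \eqref{bdry} is sharp in every $N$ of dimension at least two. The constant in \eqref{minimal} is sharp in Euclidean space for every orientable topological type.
\end{thm}

To our knowledge, \eqref{minimal} is new even in $\IR^3$. Branch points and rectifiable boundaries, as in the Plateau--Douglas problem, can be allowed.

\begin{cor}\label{cor1}
Let $f:M\to\IR^n$ be continuous on $M$, and harmonic and weakly conformal in the interior. Suppose that $f|_{\partial M}$ has finite total length $L$. Then, for any two interior points, the infimum of the lengths of $f\circ\gamma$ over the curves $\gamma$ joining them is at most $L/2$.
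\end{cor}

In Euclidean space the smooth surface can be given up altogether. Let $V$ be a rectifiable $2$-varifold in $\IR^n$ with weight measure $\mu$ and compact support $\Sigma$. We assume that its density $\Theta$ is at least $1$ almost everywhere and that its first variation is a finite measure:
$$
\int\dv_VY\,d\mu=\int\langle Y,\nu\rangle\,d\|\delta V\|,\qquad|\nu|=1,
$$
for all smooth vector fields $Y$. For a smooth embedded surface, $\|\delta V\|(\IR^n)=L+\int|\mathbf H|\,dA$. Following \cite{Menne}, we call $V$ \emph{indecomposable} if every Borel set $E$ with
\begin{equation}\label{split}
\int_E\dv_VY\,d\mu=\int_E\langle Y,\nu\rangle\,d\|\delta V\|\quad\mbox{for all smooth }Y
\end{equation}
satisfies $\mu(E)=0$ or $\mu(\IR^n\setminus E)=0$.

\begin{thm}\label{thm3}
If $V$ is as above and indecomposable, then any two points of $\Sigma$ are joined by a curve in $\Sigma$ of length at most $\frac12\|\delta V\|(\IR^n)$. The constant $1/2$ is sharp.
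\end{thm}

This admits infinite topology and the triple junctions of soap films, which contribute nothing to $\delta V$.

In view of \eqref{minimal}, one might expect the first assertion of Theorem \ref{thmC} to hold for the intrinsic diameter as well. It does not.

\begin{thm}\label{thm4}
There is a smooth embedded sphere $M\subset\IR^3$ of positive mean curvature such that
$$
\dint M>\frac1{2\pi}\int_M|\mathbf H|\,dA .
$$
\end{thm}

The idea behind Theorem \ref{thm1} is to differentiate twice, with respect to $t$, the mean distance between the images of two points of $C_t$. Similar computations underlie Baernstein's star function \cite{Baer} and the bilinear virial identities for dispersive equations \cite{PV}. For Theorem \ref{thm3} we use a known determinant inequality and the projection method from work on the Michael--Simon inequality \cite{DP,FT}, with one of the two linear coordinates replaced by an approximate Green function. Section \ref{sec2} contains the proofs.

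\section{Proofs of Main Theorems and related results}\label{sec2}

We first record the standard properties of $u$, which follow from the theory of closed surfaces by doubling. The function $u$ is smooth and harmonic on $M_0=M\setminus\{a,b\}$, its critical points are isolated, and $\partial_\nu u=0$ on $\partial M\cap M_0$. In a suitable isothermal coordinate $z$ centred at $a$,
\begin{equation}\label{pole}
u=\frac1{2\pi}\log|z|\ \mbox{ on a disk},\qquad\mbox{or}\qquad u=\frac1\pi\log|z|\ \mbox{ on a half-disk},
\end{equation}
according as $a\notin\partial M$ or $a\in\partial M$. The same holds for $-u$ at $b$. In particular, $u:M_0\to\IR$ is proper and $|\nabla u|$ is integrable. Taking for $\varphi$ in \eqref{green} a function of $u$, we find that
\begin{equation}\label{flux}
\int_Mk(u)|\nabla u|^2\,dA=\int_\IR k(t)\,dt\quad\mbox{for all }k\in C_c^\infty(\IR).
\end{equation}
Since $\partial_\nu u=0$, a regular value $t$ of $u$ is also a regular value of $u|_{\partial M}$. Hence $C_t$ is a compact one-dimensional manifold with boundary in $\partial M$, and it varies smoothly with $t$. We orient its components arbitrarily and parametrize them by arc length.

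The next lemma is the main step.

\begin{lem}\label{lem1}
Let $\Psi$ be a smooth convex function on $N\times N$ whose gradients $\nabla_1\Psi$ and $\nabla_2\Psi$ in the two variables have length at most $1$. Let $f:M\to N$ be smooth and put $G(x,y)=\Psi(f(x),f(y))$. Then
$$
\int_\IR\Big(\int_{C_t}\int_{C_t}\Big|\frac{\partial^2G}{\partial s\,\partial s'}\Big|\,ds\,ds'\Big)dt\le\Lambda(f),
$$
where $s$ and $s'$ are the arc length parameters of $x$ and $y$.
\end{lem}

\begin{proof}
On $M_0\times M_0$ write
$$
\xi=\nabla u(x),\quad\eta=\nabla u(y),\quad\partial_\xi G=\langle\xi,\nabla_xG\rangle,\quad\partial_\eta G=\langle\eta,\nabla_yG\rangle,
$$
and consider the vector field
$$
Z=\big(\,|\eta|^2\nabla_xG+(\partial_\eta G)\,\xi,\ \ |\xi|^2\nabla_yG+(\partial_\xi G)\,\eta\,\big).
$$
It satisfies
\begin{equation}\label{tangent}
\langle Z,(\xi,0)\rangle=\langle Z,(0,\eta)\rangle=|\eta|^2\partial_\xi G+|\xi|^2\partial_\eta G,
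\end{equation}
so the derivative of $u(x)-u(y)$ along $Z$ is zero. As $u$ is harmonic,
$$
\dv Z=|\eta|^2\Delta_xG+|\xi|^2\Delta_yG+2\,\partial_\xi\partial_\eta G .
$$

At a point where $\xi$ and $\eta$ are nonzero, complete $e=\xi/|\xi|$ and $e'=\eta/|\eta|$ to orthonormal bases $e,T$ of $T_xM$ and $e',T'$ of $T_yM$. Let $Q\ge0$ be the quadratic form on $T_xM\oplus T_yM$ obtained by pulling back the Hessian of $\Psi$ under $f\times f$. By the chain rule,
$$
\Delta_xG=Q(e,0)+Q(T,0)+\langle\nabla_1\Psi,\tau(f)(x)\rangle,
$$
and similarly for $\Delta_yG$. Moreover, $Q(X,X')=Q(X,0)+Q(0,X')+2\,\partial_X\partial_{X'}G$ for $X\in T_xM$ and $X'\in T_yM$. Therefore
\begin{align*}
\dv Z={}&Q(|\eta|e,|\xi|e')+|\eta|^2Q(T,0)+|\xi|^2Q(0,T')\\
&+|\eta|^2\langle\nabla_1\Psi,\tau(f)(x)\rangle+|\xi|^2\langle\nabla_2\Psi,\tau(f)(y)\rangle .
\end{align*}
Put $\kappa=|\partial_T\partial_{T'}G|$. We discard the first term and use $Q(|\eta|T,\pm|\xi|T')\ge0$ for the next two. This gives, almost everywhere,
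\begin{equation}\label{divZ}
2|\xi||\eta|\kappa\le\dv Z+|\eta|^2|\tau(f)(x)|+|\xi|^2|\tau(f)(y)| .
\end{equation}

Let $k\ge0$ be smooth, with support in $[-1,1]$ and integral $1$. Let $\chi:\IR\to[0,1]$ be smooth and compactly supported, with $\chi=1$ on $[-R,R]$ and $|\chi'|\le1$. Put
$$
\tilde k(x,y)=k(u(x)-u(y)),\qquad w(x,y)=\tilde k(x,y)\,\chi(u(x)).
$$
Then $w$ has compact support in $M_0\times M_0$, and \eqref{flux} gives
\begin{equation}\label{unit}
\int_M\tilde k\,|\eta|^2\,dA(y)=1\ \mbox{ for each }x,\qquad\int_M\tilde k\,|\xi|^2\,dA(x)=1\ \mbox{ for each }y .
\end{equation}
Multiply \eqref{divZ} by $w$, integrate over $M\times M$, and apply the divergence theorem in each variable. Three kinds of terms appear on the right.

By \eqref{unit}, the tension terms contribute at most $2\int_M|\tau(f)|\,dA$.

For $x\in\partial M$ we have $\langle\xi,\nu\rangle=0$, so the normal component of $Z$ is $|\eta|^2\langle\nabla_xG,\nu\rangle\le|\eta|^2|\partial_\nu f(x)|$. The case $y\in\partial M$ is symmetric. By \eqref{unit}, the boundary terms contribute at most $2\int_{\partial M}|\partial_\nu f|\,ds$.

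The remaining term is the integral of $-\langle Z,\nabla w\rangle$. By \eqref{tangent},
$$
|\langle Z,\nabla w\rangle|\le\|df\|_\infty\,\tilde k\,|\chi'(u(x))|\,\big(|\eta|^2|\xi|+|\xi|^2|\eta|\big).
$$
This vanishes unless both $|u(x)|$ and $|u(y)|$ are at least $R-1$. By \eqref{unit}, its integral is at most $2\|df\|_\infty\int_{\{|u|\ge R-1\}}|\nabla u|\,dA$, which tends to zero as $R\to\infty$.

It follows that $\iint\tilde k\,|\xi||\eta|\kappa\,dA\,dA\le\Lambda(f)$. By the coarea formula this reads
$$
\int_\IR\int_\IR k(t-t')K(t,t')\,dt'\,dt\le\Lambda(f),\qquad K(t,t')=\int_{C_t}\int_{C_{t'}}\kappa\,ds'\,ds .
$$
The function $K$ is continuous near $(t,t)$ for each regular value $t$. Letting the support of $k$ shrink to $0$, we obtain $\int K(t,t)\,dt\le\Lambda(f)$ from Fatou's lemma.
\end{proof}

Two known results are needed for Theorem \ref{thm3}. The first is a product form of Serre's determinant inequality \cite{Serre}, of the kind attributed to Alberti; compare \cite{DP,FT}. We include a proof because the constant matters. Norms of measures are total variations.

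\begin{lem}\label{lem2}
Let $A$ be a finite, compactly supported measure on $\IR^2$ with values in the positive semidefinite symmetric $2\times2$ matrices. Suppose that $\alpha=\partial_tA_{11}+\partial_sA_{12}$ and $\beta=\partial_tA_{12}+\partial_sA_{22}$ are finite measures. If $B\ge0$ is a measurable matrix function with $B\,dt\,ds\le A$, then
$$
\int_{\IR^2}\det B\,dt\,ds\le\frac14\|\alpha\|\,\|\beta\| .
$$
\end{lem}

\begin{proof}
The determinant is monotone on positive semidefinite matrices. By mollification and Fatou's lemma, we may thus assume that $A=B$ is smooth. Set
$$
\rho(t,s)=A_{11}(t,s)+\int_t^\infty\alpha_+(r,s)\,dr+\int_{-\infty}^t\alpha_-(r,s)\,dr .
$$
Then $\rho\ge A_{11}\ge0$ and $\partial_t\rho=-\partial_sA_{12}$. Hence $\int\rho(t,s)\,ds$ is independent of $t$. For very negative $t$ it equals $\iint\alpha_+=\frac12\|\alpha\|$, because $\iint\alpha=0$. The function
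$$
w(t,s)=\int_{-\infty}^s\rho(t,r)\,dr-\frac14\|\alpha\|
$$
therefore satisfies $|w|\le\frac14\|\alpha\|$, $w_s=\rho$ and $w_t=-A_{12}$. Consequently,
\[
\iint\det A\le\iint(w_sA_{22}+w_tA_{12})=-\iint w\beta\le\frac14\|\alpha\|\,\|\beta\| .\qedhere
\]
\end{proof}

The second is a special case of a theorem of Menne.

\begin{Thm}[{\cite[Theorem 11.2]{Menne}}]\label{thmD}
Let $V$ be a compactly supported rectifiable $2$-varifold with $\Theta\ge1$ and finite first variation. Let $u$ be a real Borel function and $\xi\in L^1(\mu;\IR^n)$. Suppose that
$$
\int\big(\gamma(u)\dv_VY+\gamma'(u)\langle\xi,Y\rangle\big)\,d\mu=\int\gamma(u)\langle Y,\nu\rangle\,d\|\delta V\|
$$
for all smooth vector fields $Y$ and all smooth $\gamma:\IR\to\IR$ with compactly supported derivative. Then $u$ is approximately differentiable along $V$ at $\mu$-almost every point, with approximate tangential gradient $\xi$.
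\end{Thm}

By \cite[3.1.16]{Fed}, it follows that $\mu$-almost all of $\Sigma$ is a countable disjoint union of Borel subsets of $C^1$ surfaces, on each of which $u$ agrees with a $C^1$ function having tangential gradient $\xi$.

\subsection{Proof of Theorem \ref{thm1}}
The distance function $d$ of $N$ is convex on $N\times N$ \cite[Proposition II.2.2]{BH}, and $d^2$ is smooth. Thus Lemma \ref{lem1} applies to $\Psi_\varepsilon=(d^2+\varepsilon^2)^{1/2}$. Let $G_\varepsilon$ be the corresponding function on $M\times M$. Denote by $K^+_\varepsilon(t)$ and $K^-_\varepsilon(t)$ the integrals over $C_t\times C_t$ of the positive and negative parts of $\partial_s\partial_{s'}G_\varepsilon$. Then
\begin{equation}\label{Kpm}
\int_\IR\big(K_\varepsilon^+(t)+K_\varepsilon^-(t)\big)\,dt\le\Lambda(f).
\end{equation}
Let $\varepsilon\to0$ along a sequence. We claim that, for every regular value $t$,
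\begin{equation}\label{diag}
\liminf K_\varepsilon^-(t)\ge2\,\ell_f(t).
\end{equation}

Write $\gamma(s)$ for the restriction of $f$ to a component of $C_t$, and put $D(s,s')=d(\gamma(s),\gamma(s'))$. The function $D^2$ is smooth, nonnegative and zero on the diagonal. Near the diagonal we therefore have $D=|s-s'|\sqrt{g(s,s')}$, where $g$ is smooth and $g(s,s)=|\gamma'(s)|^2$. Fix an interior parameter $s$ with $\gamma'(s)\ne0$. For small $\delta>0$,
\begin{align*}
\int_{C_t}(\partial_s\partial_{s'}G_\varepsilon)_-\,ds'&\ge-\int_{s-\delta}^{s+\delta}\partial_s\partial_{s'}G_\varepsilon\,ds'\\
&=(\partial_1G_\varepsilon)(s,s-\delta)-(\partial_1G_\varepsilon)(s,s+\delta),
\end{align*}
where $\partial_1$ is the derivative in the first parameter. As $\varepsilon\to0$, the right side tends to $(\partial_1D)(s,s-\delta)-(\partial_1D)(s,s+\delta)$. This in turn tends to $2|\gamma'(s)|$ as $\delta\to0$. Integration in $s$ and Fatou's lemma prove \eqref{diag}.

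From \eqref{Kpm}, \eqref{diag} and Fatou's lemma we get
\begin{equation}\label{remainder}
2\int_\IR\ell_f(t)\,dt+\int_\IR\liminf K_\varepsilon^+(t)\,dt\le\Lambda(f),
\end{equation}
which implies \eqref{main}. If $M$ is closed, then $C_t$ consists of closed curves, so $\partial_s\partial_{s'}G_\varepsilon$ has integral zero over $C_t\times C_t$. Hence $K_\varepsilon^+=K_\varepsilon^-$, and \eqref{diag} and \eqref{remainder} give the constant $1/4$.

We turn to sharpness. Composing with a unit speed geodesic line, we may assume that $N=\IR$. By \eqref{pole}, a punctured neighbourhood of $a$ has conformal coordinates $(t,\vartheta)$ with $t=u<t_0$. Here $\vartheta\in[0,1]$ if $a\in\partial M$, and $\vartheta\in\IR/\mathbb Z$ if $M$ is closed. Choose $\chi\in C_c^\infty((-\infty,0))$ with $\chi\ge0$ and $\int\chi=1$. For large $R$, let $f=q(\vartheta)\chi(t/R)$ in this neighbourhood and $f=0$ elsewhere. Then $\int\ell_f\,dt=R\int_0^1|q'|\,d\vartheta$.

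If $a\in\partial M$, take $q(\vartheta)=\vartheta$, so that $\Lambda(f)=2R+O(1/R)$. If $M$ is closed, then $\Lambda(f)=R\int_0^1|q''|\,d\vartheta+O(1/R)$. In this case take for $q$ a mollification of $\operatorname{dist}(\vartheta,\mathbb Z)$, for which $\int|q''|=4$ and $\int|q'|$ is as close to $1$ as we wish. Letting $R\to\infty$ shows that neither constant can be lowered. \hfill$\Box$

\subsection{Proofs of Theorem \ref{thm2} and Corollary \ref{cor1}}
Let $f:M\to N$ be smooth and weakly conformal, so that $|df(X)|=\lambda|X|$ for a continuous function $\lambda\ge0$. Let $d_f(a,x)$ be the infimum of the lengths of $f\circ\gamma$ over the curves $\gamma$ from $a$ to $x$. The function $\varphi=d_f(a,\cdot)$ is Lipschitz, and $|\nabla\varphi|\le\lambda$ almost everywhere. By \eqref{green} and the coarea formula,
\begin{equation}\label{dist}
d_f(a,b)\le\int_M\lambda|\nabla u|\,dA=\int_\IR\ell_f(t)\,dt .
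\end{equation}
Conformality also shows that $\int_{\partial M}|\partial_\nu f|\,ds$ is the length of $f|_{\partial M}$.

Now let $f$ be an immersion and give $M$ the induced metric. Then $\tau(f)=\mathbf H$ and $\Lambda(f)=L+\int_M|\mathbf H|\,dA$. Choose $a,b$ at distance $\dint M$. By \eqref{dist} and Theorem \ref{thm1} we obtain \eqref{closed}, and \eqref{bdry} with $\le$ in place of $<$.

To see that the inequality is strict, let $t\to-\infty$. By \eqref{pole}, the curve $f|_{C_t}$, rescaled in normal coordinates at $f(a)$, converges smoothly to a unit circle or semicircle. The rescaled metric of $N$ converges smoothly to the Euclidean one. For the limit curve, $D(s,s')=2|\sin\frac{s-s'}2|$ has positive mixed derivative off the diagonal. Hence, for all sufficiently negative $t$, there is a nonempty open subset of $C_t\times C_t$ on which $D>0$ and $\partial_s\partial_{s'}D>0$. The second integral in \eqref{remainder} is therefore positive. This proves \eqref{bdry}. By \eqref{closed}, a compact minimal surface in $N$ has nonempty boundary, so \eqref{minimal} follows.

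For sharpness, take any smooth surface in $N$ and a minimizing geodesic segment of length $l$ in its interior. The segment has smoothly bounded thin neighbourhoods with $\dint\ge l$, $L\to2l$ and $\int|\mathbf H|\,dA\to0$. Thus the constant in \eqref{bdry} is sharp. Next, every compact connected orientable surface with nonempty boundary can be immersed in a plane, and the immersion is minimal. Attaching a strip of length $l$ along a boundary arc and rounding the corners preserves the topological type. It gives $\dint M\ge l-O(1)$ and $L=2l+O(1)$ as $l\to\infty$. This finishes the proof of Theorem \ref{thm2}.

For Corollary \ref{cor1}, identify a collar of each boundary curve conformally with an annulus $r_0\le|z|\le1$. There we write $f=P+h$, where $P$ is the Poisson integral in $\ID$ of the values of $f$ on $|z|=1$. The harmonic function $h$ vanishes on $|z|=1$ and extends across it by reflection. So the length of $h$ along $|z|=r$ tends to $0$ as $r\to1$. The length of $P$ along $|z|=r$ is at most that of $f$ along $|z|=1$, because the Poisson kernel is a probability density.

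Let $M_r$ be obtained from $M$ by deleting the collars $r<|z|\le1$. We have shown that $\limsup_{r\to1}\Lambda(f|_{M_r})\le L$. It remains to apply \eqref{dist} and \eqref{main} on $M_r$. \hfill$\Box$

\subsection{Proof of Theorem \ref{thm3}}
Put $m=\mu+\|\delta V\|$, a finite measure with support $\Sigma$. In this proof $\nabla$ is the tangential gradient along $V$. Let $\mathcal W$ be the closure in $L^2(m)\times L^2(\mu;\IR^n)$ of the pairs $(\varphi,\nabla\varphi)$ with $\varphi\in C^\infty(\IR^n)$. We denote its elements by $(w,\nabla w)$, or simply by $w$. By approximation,
\begin{equation}\label{parts}
\int\big(w\dv_VY+\langle\nabla w,Y\rangle\big)\,d\mu=\int w\langle Y,\nu\rangle\,d\|\delta V\|
\end{equation}
for $w\in\mathcal W$ and smooth $Y$. Also by approximation, $\mathcal W$ is closed under composition with smooth functions of one or two variables having bounded gradient, and the chain rule holds. Hence Theorem \ref{thmD} applies to every element of $\mathcal W$.

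We first show that $\nabla w=0$ forces $w$ to be constant $m$-almost everywhere. Apply \eqref{parts} to $\gamma(w)$ and let $\gamma$ increase to the indicator function of $(c,\infty)$. We see that $\{w>c\}$ satisfies \eqref{split} for every $c$. So $w$ equals a constant $c_0$ almost everywhere with respect to $\mu$. If now $\gamma$ vanishes exactly at $c_0$, then \eqref{parts} shows that the measure $\gamma(w)\nu\|\delta V\|$ is zero. Thus $w=c_0$ also $\|\delta V\|$-almost everywhere.

Next we construct a substitute for the Green function. Fix $a,b\in\Sigma$ and $r>0$, and put
$$
h=\frac{\mathbf 1_{B(b,r)}}{m(B(b,r))}-\frac{\mathbf 1_{B(a,r)}}{m(B(a,r))} .
$$
For $\varepsilon>0$, the Riesz representation theorem yields $u=u_\varepsilon\in\mathcal W$ such that
\begin{equation}\label{weak}
\int\langle\nabla u,\nabla w\rangle\,d\mu=\int h_\varepsilon w\,dm\quad\mbox{for all }w\in\mathcal W,\qquad h_\varepsilon=h-\varepsilon u .
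\end{equation}
Take $w=\gamma(u)$, where $\gamma$ is nondecreasing and vanishes exactly on $(-\infty,\|h\|_\infty/\varepsilon]$. This gives $u\le\|h\|_\infty/\varepsilon$, and in the same way $u$ is bounded below. Taking $w=\varepsilon u$ gives
\begin{equation}\label{energy}
\varepsilon\int|\nabla u|^2\,d\mu+\int(\varepsilon u)^2\,dm=\int h\,\varepsilon u\,dm .
\end{equation}
Thus $\varepsilon u_\varepsilon$ stays bounded in $L^2(m)$ as $\varepsilon\to0$, and its gradient tends to zero in $L^2(\mu)$. Every weak limit point in $\mathcal W$ is therefore constant. Since $\int h\,dm=0$, the right side of \eqref{energy} tends to zero. We conclude that $h_\varepsilon\to h$ in $L^2(m)$.

The estimate that takes the place of Theorem \ref{thm1} is
\begin{equation}\label{L1}
\int|\nabla u|\,d\mu\le\frac14\,\|h_\varepsilon\|_{L^1(m)}\,\|\delta V\|(\IR^n).
\end{equation}
To prove it, fix a unit vector $e\in\IR^n$, and put $v(x)=\langle e,x\rangle$ and $\Phi=(u,v)$. Let $\Gamma$ be the Gram matrix of $\nabla u$ and $\nabla v$, let $J=\sqrt{\det\Gamma}$, and let $A$ be the image of the matrix measure $\Gamma\mu$ under $\Phi$. For $\zeta\in C_c^\infty(\IR^2)$ we use $w=\zeta\circ\Phi$ in \eqref{weak}, and in \eqref{parts} with $Y=e$. This yields
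\begin{align*}
\int\zeta_t\,dA_{11}+\int\zeta_s\,dA_{12}&=\int(\zeta\circ\Phi)\,h_\varepsilon\,dm,\\
\int\zeta_t\,dA_{12}+\int\zeta_s\,dA_{22}&=\int(\zeta\circ\Phi)\,\langle e,\nu\rangle\,d\|\delta V\| .
\end{align*}
So Lemma \ref{lem2} applies, with $\|\alpha\|\le\|h_\varepsilon\|_{L^1(m)}$ and $\|\beta\|\le\int|\langle e,\nu\rangle|\,d\|\delta V\|$.

Let $S$ be the set of points with $J>0$ and $\Theta\ge1$ in the union of the pieces described after Theorem \ref{thmD}. The area formula shows that $A\ge B\,dt\,ds$, where
$$
B(z)=\sum_{x\in S\cap\Phi^{-1}(z)}\Theta(x)\,\frac{\Gamma(x)}{J(x)} .
$$
Each matrix $\Gamma/J$ has determinant $1$, and the determinant is superadditive on positive semidefinite matrices. Hence $\det B(z)\ge\sum\Theta(x)^2\ge\sum\Theta(x)$. By the area formula again and Lemma \ref{lem2},
$$
\int J\,d\mu\le\int_{\IR^2}\det B\le\frac14\,\|h_\varepsilon\|_{L^1(m)}\int|\langle e,\nu\rangle|\,d\|\delta V\| .
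$$
Here $J=|\nabla u|\,|\langle e,T\rangle|$, where $T$ is a unit tangent vector orthogonal to $\nabla u$. The functions $|\langle e,T\rangle|$ and $|\langle e,\nu\rangle|$ have the same mean over the sphere $|e|=1$. Averaging in $e$ proves \eqref{L1}.

Let $\varphi$ be smooth with $|\nabla\varphi|\le1$ on $\Sigma$. By \eqref{weak}, $\int h_\varepsilon\varphi\,dm$ is at most the right side of \eqref{L1}. Let $\varepsilon\to0$, use $\|h\|_{L^1(m)}\le2$, and then let $r\to0$. We arrive at
\begin{equation}\label{osc}
\varphi(b)-\varphi(a)\le l,\qquad l:=\tfrac12\|\delta V\|(\IR^n).
\end{equation}
Let $U_\delta$ be the open $\delta$-neighbourhood of $\Sigma$. Let $d_\delta(x)\in[0,\infty]$ be the infimum of the lengths of the curves in $U_\delta$ from $a$ to $x$. The function $\min(d_\delta,l+1)$ is locally $1$-Lipschitz on $U_\delta$. Applying \eqref{osc} to its mollifications, cut off away from $\Sigma$, gives $d_\delta(b)\le l$. So $a$ and $b$ are joined in $U_\delta$ by a curve of length at most $l+\delta$. As $\delta\to0$, the Arzel\`a--Ascoli theorem provides a curve in $\Sigma$ from $a$ to $b$ of length at most $l$.

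Thin planar rectangles show that the constant is sharp. \hfill$\Box$

\subsection{Proof of Theorem \ref{thm4}}
The surface will be a long tube with slowly varying convex cross-sections. For a finite chain $K_0,\dots,K_J$ of planar convex bodies with support functions $h_0,\dots,h_J$, put
$$
\sigma=\sum_{j=1}^J\|h_j-h_{j-1}\|_2,\qquad\lambda=\min\Big\{\sum_{j=1}^J|x_j-x_{j-1}|:\ x_j\in\partial K_j\Big\},
$$
where $\|h\|_2^2=\frac1{2\pi}\int_0^{2\pi}h(\theta)^2\,d\theta$. We first find a chain with
\begin{equation}\label{chain}
\lambda^2>2\sigma^2 .
\end{equation}

Let $P$ be an equilateral triangle inscribed in the unit circle. The support functions of $P$ and $-P$ differ by at most $1/2$, and every vertex of $P$ is at distance at least $1$ from every vertex of $-P$. For small $\delta>0$, let $P_\delta$ be the hexagon obtained by pushing the midpoint of each side of $P$ outward through the distance $\delta$. The support functions of $P_\delta$ and $P$ differ by at most $\delta$, and only on a set of angles of measure $O(\delta)$. Their $L^2$ distance is thus $O(\delta^{3/2})$. On the other hand, there is an absolute constant $c>0$ such that a point of $\partial P$ at distance at least $1/10$ from the vertices is at distance at least $c\delta$ from $\partial P_\delta$.

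Consider the chain
$$
P,\ P_\delta,\ P,\ \dots,\ P_\delta,\ P,\ -P,\ -P_\delta,\ -P,\ \dots,\ -P_\delta,\ -P,
$$
in which each of $P_\delta$ and $-P_\delta$ occurs $k=\lceil\delta^{-5/4}\rceil$ times. Then $\sigma\le\frac12+O(\delta^{1/4})$. Suppose that points $x_j\in\partial K_j$ are given. If one of them is within $1/10$ of a vertex of $P$ and another is within $1/10$ of a vertex of $-P$, then $\sum|x_j-x_{j-1}|\ge4/5$. Otherwise one half of the chain contributes at least $ck\delta\ge c\delta^{-1/4}$. Hence $\lambda\ge4/5$ for small $\delta$, and \eqref{chain} follows from $16/25>1/2$.

Fix such a chain. Both $\sigma$ and $\lambda$ are continuous with respect to the Hausdorff metric. We may therefore assume that every $h_j$ is smooth with $h_j+h_j''>0$, and that \eqref{chain} still holds. Traverse the polygonal path $h_0,\dots,h_J$ in $L^2$ at constant speed in unit time, pausing briefly at each vertex, and mollify in time. This produces a smooth family $g(\theta,z)$, $0\le z\le1$, of support functions with $g+g_{\theta\theta}>0$. It passes through $h_0,\dots,h_J$ in order, is independent of $z$ near $0$ and $1$, and satisfies
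$$
E:=\int_0^1\|g_z(\cdot,z)\|_2^2\,dz<\frac{\lambda^2}2 .
$$
Extend $g$ to be even and $2$-periodic in $z$, and put $h(\theta,z)=g(\theta,z/R)$ for large $R$.

With $e=(\cos\theta,\sin\theta,0)$, $e'=de/d\theta$ and $e_3=(0,0,1)$, consider the embedded tube
$$
X(\theta,z)=h\,e+h_\theta\,e'+z\,e_3 .
$$
Put $\rho=h+h_{\theta\theta}$ and $W=(1+h_z^2)^{1/2}$. Then $X_\theta=\rho e'$ and $X_z=h_ze+h_{\theta z}e'+e_3$. The outer unit normal is $(e-h_ze_3)/W$, the area element is $\rho W\,d\theta\,dz$, and the second fundamental form is $(\rho\,d\theta^2-h_{zz}\,dz^2)/W$. Hence the sum $H$ of the principal curvatures satisfies
$$
H\,dA=\Big(1+\frac{h_{\theta z}^2-\rho h_{zz}}{W^2}\Big)d\theta\,dz .
$$
For large $R$ this is positive, since $\rho h_{zz}=O(R^{-2})$. On the segment $0\le z\le R$, integration by parts in $z$ and then in $\theta$ gives
$$
-\iint\frac{\rho h_{zz}}{W^2}=\iint(h_z+h_{z\theta\theta})\arctan h_z=\iint h_z\arctan h_z-\iint\frac{h_{\theta z}^2}{W^2} .
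$$
On this segment, and on each of its reflected copies, we thus have
$$
\frac1{2\pi}\int|\mathbf H|\,dA=\frac1{2\pi}\iint(1+h_z\arctan h_z)\,d\theta\,dz\le R+\frac ER .
$$

A curve on the tube that crosses a segment meets the cross-sections $\partial K_0,\dots,\partial K_J$ in this order or in the reverse order. By Minkowski's inequality, its length is at least $\sqrt{R^2+\lambda^2}$. Since $2E<\lambda^2$, we can fix $R$ so large that
$$
\sqrt{R^2+\lambda^2}>R+\frac ER .
$$

Finally, take $2i$ consecutive segments, starting at $z=0$. Near both ends the tube is a cylinder over $\partial K_0$. Close the ends with fixed smooth convex caps of positive mean curvature. The resulting embedded sphere $M_i$ satisfies
$$
\dint M_i\ge2i\sqrt{R^2+\lambda^2},\qquad\frac1{2\pi}\int_{M_i}|\mathbf H|\,dA\le2i\Big(R+\frac ER\Big)+C,
$$
with $C$ independent of $i$. For large $i$, it has the required property. \hfill$\Box$

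\medskip
Theorems \ref{thm2} and \ref{thm4} leave one constant undetermined.

\begin{prob}
Find the least $C$ such that $\dint M\le C\int_M|\mathbf H|\,dA$ for every closed connected surface immersed in $\IR^3$. By the results above, $1/(2\pi)<C\le1/4$.
\end{prob}

\end{document}
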